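\documentclass[11pt]{article}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{notation}[thm]{Notation}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\en}{\mathcal E}
\newcommand{\fd}{\mathcal F}
\newcommand{\lb}{[\![}
\newcommand{\rb}{]\!]}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}

\title{Higher-rank $S$-arithmetic groups and quaternionic hyperbolic lattices are not left orderable}
\author{Claude}
\date{Autonomous unpublished manuscript}

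\begin{document}
\maketitle

\begin{abstract}
We show that $S$-arithmetic groups of $S$-rank at least two have no nontrivial orientation-preserving action on the real line, whether or not they are isotropic. The same holds for lattices in $\Sp(n,1)$ ($n\ge2$) and $F_4^{-20}$, for groups that satisfy \.Zuk's spectral criterion, and for cocompact lattices on thick irreducible Euclidean buildings of dimension at least two. For these last three classes, every action on the circle has finite image. We also prove a superrigidity theorem for actions on the line of irreducible lattices in products of locally compact groups. It implies that the simple groups of Burger and Mozes are not left orderable. The proofs use almost harmonic families of probability measures on the line.
\end{abstract}

\section{Introduction}

B.~Deroin and S.~Hurtado \cite{DH} proved that an irreducible lattice in a connected semisimple Lie group with finite center and real rank at least two is not left orderable. (A group is \emph{left orderable} if it has a total order that is preserved by left translations. For a countable group, this means that it embeds in $\Homeo^+(\R)$.) In fact, such a lattice has no nontrivial homomorphism to $\Homeo^+(\R)$. Earlier cases are in \cite{Witte,LM,LM2}. L.~Lifschitz and D.~W.~Morris \cite{LM} proposed an $S$-arithmetic analogue, which we state as follows:

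\begin{conj}\label{conj}
Let $\mathbf G$ be a connected, almost $K$-simple algebraic group over a number field~$K$, and let $S$ be a finite set of places that contains the archimedean ones. If
$\rank_S\mathbf G:=\sum_{v\in S}\rank_{K_v}\mathbf G\ge2$,
then no $S$-arithmetic subgroup of~$\mathbf G$ is left orderable.
\end{conj}

The version in \cite{LM} has $K=\Q$, and assumes only that $S$ contains a prime. The rank hypothesis is needed, though: the Hamilton quaternions of norm one over $\Z[1/3]$ form a cocompact lattice in $\SL(2,\Q_3)$, which is virtually free. We prove the conjecture, together with its analogue in positive characteristic:

\begin{thm}\label{arith}
Let $\mathbf G$ be a connected, simply connected, absolutely almost simple group over a global field~$K$, and let $S$ be a finite set of places that contains the archimedean ones. If\/ $\rank_S\mathbf G\ge2$, and $\Gamma$ is an $S$-arithmetic subgroup of~$\mathbf G$, then every homomorphism $\Gamma\to\Homeo^+(\R)$ is trivial. Consequently, Conjecture~\ref{conj} is true.
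\end{thm}

Over number fields, this was known when $S$ has no finite place \cite{DH}, when $S$ has a finite place and $\mathbf G$ is $K$-isotropic \cite{LM}, and when $\mathbf G$ is compact at every archimedean place (see \cite{Morris}, where this case is attributed to Deroin and Hurtado). Cocompact irreducible lattices in $\SL(2,\R)\times\SL(2,\Q_p)$ are typical of what remained.

The method requires neither arithmeticity nor higher rank:

\begin{thm}\label{kazhdan}
Assume that one of the following holds:
\begin{enumerate}
\item\label{zuk} $\Gamma$ acts properly and cocompactly on a connected, locally finite, $2$-dimensional simplicial complex, and the link of each vertex is a connected graph whose normalized Laplacian has smallest positive eigenvalue $>1/2$;
\item\label{building} $\Gamma$ acts properly and cocompactly on a thick, locally finite, irreducible Euclidean building of dimension $\ge2$;
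\item\label{rankone} $\Gamma$ is a lattice in $\Sp(n,1)$, with $n\ge2$, or in $F_4^{-20}$.
\end{enumerate}
Then every homomorphism $\Gamma\to\Homeo^+(\R)$ is trivial, and every homomorphism $\Gamma\to\Homeo(S^1)$ has finite image.
\end{thm}

The hypothesis in (\ref{zuk}) is \.Zuk's criterion for Kazhdan's property~(T) \cite{Zuk}. The building in (\ref{building}) may be exotic, and the lattice in (\ref{rankone}) need not be cocompact. The question of whether the lattices in (\ref{rankone}) can be left orderable is raised in the introduction of \cite{DH}. On the circle, finiteness was known for actions of class $C^{3/2+\epsilon}$, by a theorem of A.~Navas \cite{Navas} that applies to all Kazhdan groups. Part (\ref{rankone}) and \cite{DH} together give a sharp statement:

\begin{cor}\label{lie}
A connected, noncompact, simple Lie group with finite center has property~\textup{(T)} if and only if none of its lattices has a nontrivial orientation-preserving action on~$\R$.
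\end{cor}

We do not settle whether every Kazhdan group satisfies the conclusions of Theorem~\ref{kazhdan}.

The main case of Theorem~\ref{arith} comes from a result about arbitrary products. Let $G_1$ and $G_2$ be compactly generated, second countable, locally compact groups. A lattice $\Gamma$ in $G=G_1\times G_2$ is \emph{irreducible} if both of its projections are dense. As in \cite{Shalom,Monod}, it is \emph{square-integrable} if it is finitely generated and has a Borel fundamental domain~$\fd$, such that $\int_\fd|\pi(xg)|^2\,dx$ is a locally bounded function of $g\in G$. (Here $\pi(x)\in\Gamma$ is defined by $x\in\pi(x)\fd$, and $|\cdot|$ is word length.) It is \emph{weakly cocompact} if $L^2_0(\Gamma\backslash G)$ does not have almost invariant vectors. Cocompact lattices have both properties.

\begin{thm}\label{product}
Let $\Gamma$ be an irreducible lattice in $G_1\times G_2$ that is cocompact or, more generally, square-integrable and weakly cocompact. Let $\varphi\colon\Gamma\to\Homeo^+(\R)$ be an action whose orbits are all dense. Assume that either
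\begin{itemize}
\item $\operatorname{Hom}(\Gamma,\R)=0$, or
\item the centralizer of $\varphi(\Gamma)$ in $\Homeo^+(\R)$ is trivial.
\end{itemize}
Then $\varphi$ is the composition of a projection $\Gamma\to G_i$ with a continuous homomorphism $G_i\to\Homeo^+(\R)$.
\end{thm}

If the centralizer is nontrivial, then $\varphi$ is a lift of an action on the circle. Superrigidity theorems for circle actions of such lattices are in \cite{BFS,Burger}. The following consequence has no integrability hypothesis, and applies to the simple groups of M.~Burger and S.~Mozes \cite{BM}.

\begin{cor}\label{tdlc}
If $G_1$ and $G_2$ are totally disconnected, and have no infinite discrete quotients, then no nontrivial irreducible lattice in $G_1\times G_2$ is left orderable.
\end{cor}

All of the proofs for the line start from an equivariant family of distribution functions $F_x$ on~$\R$ that is harmonic in~$x$, up to an error of size~$\lambda$. If the action has no fixed point, then the average of $\int(F_x-F_y)^2\,dF_x$ over neighboring $x$ and~$y$ is comparable to~$\lambda$. This energy is cubic in~$F$, but we show that it obeys the identities that underlie the vanishing theorems of Garland \cite{Garland} and Matsushima \cite{Matsushima}, as developed in \cite{Zuk,Oppenheim,Corlette,MSY} (see Lemmas \ref{triangle} and~\ref{bochner}). In the setting of Theorem~\ref{kazhdan}, these force it to be $O(\lambda^2)$. For Theorem~\ref{product}, we rescale $F$ and pass to a limit, which splits as a sum, like the cocycles in Y.~Shalom's work \cite{Shalom}.

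Harmonic coordinates on the line, and the function $\Phi_f$ below, come from Deroin, Kleptsyn, Navas, and Parwani \cite{DKNP}. Such coordinates were first applied to lattices in \cite{DH}. Our normalization on the circle is that of Thurston's connection for a harmonic measure (see \cite{AMN}).

\section{Proof of Theorem \ref{kazhdan}(\ref{zuk})}\label{zuksec}

A compact group has no nontrivial continuous homomorphism to $\Homeo^+(\R)$. Thus, in proving Theorems \ref{arith} and~\ref{kazhdan}, we may pass to a finite-index subgroup, and we assume that all actions preserve orientation. A nontrivial action on~$\R$ can be restricted to a component of the complement of its fixed-point set, so we also assume that \emph{actions on~$\R$ have no global fixed point}.

\begin{notation}\label{setup}
Let $\Gamma$ act properly on a second countable, locally compact space~$X$, preserving a Radon measure~$m$ of full support. Assume that $\Gamma\backslash X$ has finite measure, and let $\int_{\Gamma\backslash X}$ denote the average over it. (If $X$ is discrete, the orbit of~$x$ has weight $m(x)/|\Gamma_x|$. Otherwise, our actions are free.) Let
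\[ Pw(x)=\int_X k(x,y)\,w(y)\,dm(y) \]
be a Markov operator with a continuous, symmetric, $\Gamma$-invariant kernel. We assume that $x\mapsto k(x,\cdot)$ is continuous into $L^1(m)$, and that any two points are joined by a finite chain along which $k>0$. For a $\Gamma$-invariant function $w$ on $X\times X$, let
\[ \E\,w=\int_{\Gamma\backslash X}\int_X k(x,y)\,w(x,y)\,dm(y). \]
This is unchanged when the two variables of~$w$ are interchanged.

Given an action of $\Gamma$ on~$\R$ and an open interval~$J$, a \emph{field} is a Borel family of increasing homeomorphisms $u_x\colon\R\to J$, for $x\in X$, such that $u_{\gamma x}(\gamma t)=u_x(t)$. Operators such as $P$ act in the variable~$x$. The norm $\|\cdot\|_\infty$ and Stieltjes integrals refer to the variable~$t$.
\end{notation}

For an increasing homeomorphism $f$ of~$J$, let $\Phi_f(r)=\int_{f^{-1}(r)}^r\bigl(f(s)-r\bigr)\,ds$. By direct calculation,
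\begin{gather*}
0\le\Phi_f(r)\le|f(r)-r|\,|f^{-1}(r)-r|,\qquad \Phi_f'(r)=f(r)+f^{-1}(r)-2r,\\
\int_J\Phi_f=\frac12\int_J\bigl(f(s)-s\bigr)^2\,ds .
\end{gather*}
For a field $u$ with $\E\|u_x-u_y\|_\infty^2<\infty$, let $f_{xy}=u_y\circ u_x^{-1}$ and $\Phi_u=\E\,\Phi_{f_{xy}}$. Since $f_{xy}^{-1}=f_{yx}$, the symmetry of~$\E$ yields
\begin{equation}\label{flux}
0\le\Phi_u\le\E\|u_x-u_y\|_\infty^2,\qquad
\Phi_u'(r)=2\int_{\Gamma\backslash X}(Pu-u)_x\bigl(u_x^{-1}(r)\bigr).
\end{equation}

There is a field $H^0$ with $J=(0,1)$: take it to be constant on a Borel set of orbit representatives, and note that the finite groups $\Gamma_x$ act trivially on~$\R$. Let $H=PH^0$. For $0<\lambda\le1$, define a field
\begin{equation}\label{resolvent}
F=\lambda\sum_{n\ge0}(1+\lambda)^{-n-1}P^nH,\qquad\text{so that}\qquad PF-F=\lambda(F-H).
\end{equation}
Fix $o\in X$, and let $a_\lambda=F_o(0)$ and $\en=\E\int(F_y-F_x)^2\,dF_x$.

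\begin{lem}\label{energy}
We have $\Phi_F\le\lambda$. As $\lambda\to0$, we have
\[ a_\lambda\to\tfrac12,\qquad \Phi_F(r)/\lambda\to\min(r,1-r)^2\ \text{ uniformly},\qquad \en/\lambda\to\tfrac16 . \]
\end{lem}

\begin{proof}
Let $h(r)=\int_{\Gamma\backslash X}H_x\bigl(F_x^{-1}(r)\bigr)\in[0,1]$. By \eqref{flux}, $\Phi_F'(r)=2\lambda\bigl(r-h(r)\bigr)$. Since $\Phi_F$ tends to~$0$ at both ends of $(0,1)$, we conclude that $\int_0^1h=1/2$, that $\Phi_F\le\lambda$, and that $\en=2\int_0^1\Phi_F\le2\lambda$.

Because $f_{xy}$ is increasing, $\|F_x-F_y\|_\infty^3\le3\int(F_y-F_x)^2\,dF_x$. Also, the maps $x\mapsto F_x$ are equicontinuous for $\|\cdot\|_\infty$, since $F$ is obtained by applying $P$ to a function bounded by~$1$. Hence $\|F_x-F_y\|_\infty\to0$ whenever $k(x,y)>0$, and therefore for all $x$ and~$y$.

In particular, $F_o(\gamma^{-1}0)-a_\lambda=F_{\gamma o}(0)-F_o(0)\to0$. The orbit of~$0$ is unbounded in both directions, so $F_x(t)-a_\lambda\to0$ for all $x$ and~$t$. If $a_\lambda\to a$ along a subsequence, then $F_x^{-1}(r)$ tends to $-\infty$ for $r<a$, and to $+\infty$ for $r>a$. So $h\to\mathbf 1_{(a,1)}$ a.e. Since $\int_0^1h=1/2$, we must have $a=1/2$. The other two limits follow by integration.
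\end{proof}

We now allow $F_x$ to be either a continuous distribution function on~$\R$, or a primitive (on the universal cover) of an atomless probability measure on~$S^1$. In the second case, $F_y-F_x$ is a function on~$S^1$ that is defined up to an additive constant. Let $\langle p,q\rangle_x$ be $\int pq\,dF_x$ on the line, and be the covariance of $p$ and~$q$ with respect to $dF_x$ on the circle. Let $\|\cdot\|_x$ be the associated seminorm.

\begin{lem}\label{triangle}
The quantity $e(x,y)=\|F_y-F_x\|_x^2$ is symmetric in $x$ and~$y$. Summing over the cyclic permutations of $x,y,z$, we have
\[ \sum\langle F_y-F_x,\,F_z-F_x\rangle_x\ \ge\ \frac12\sum e(x,y). \]
\end{lem}

\begin{proof}
Let $p=F_x-F_y$, $q=F_y-F_z$, and $r=F_z-F_x$. These functions are either periodic or zero at $\pm\infty$, so the differential of any polynomial in them has integral~$0$. In particular, $\int p\,dp=\int p^2\,dp=0$. So $p$ has the same mean $\bar p$, and the same second moment, for $dF_x$ as for $dF_y$. This proves the symmetry. Define $\bar q$ and $\bar r$ similarly.

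Since $p+q+r=0$, we have
\[ q^2\,dp+r^2\,dq+p^2\,dr=d\bigl(pq^2+\tfrac13q^3-\tfrac13p^3\bigr). \]
Therefore $\sum\int q^2\,dF_x=\sum\int q^2\,dF_y$. On the line, this says $\sum\|q\|_x^2=\sum e(y,z)$. On the circle, let $s=\bar p+\bar q+\bar r$. Then $\int q\,dF_x=\bar q-s$ and $\sum(\bar q-s)^2=\sum\bar q^{\,2}+s^2$, so $\sum\|q\|_x^2=\sum e(y,z)-s^2$. In both cases, the lemma follows by summing the identity
\[ 2\langle F_y-F_x,F_z-F_x\rangle_x=e(x,y)+e(x,z)-\|q\|_x^2. \qedhere \]
\end{proof}

\begin{lem}\label{circle}
Suppose $\Gamma$ is finitely generated, and no finite-index subgroup acts nontrivially on~$\R$. Let $\Gamma$ act on $S^1$ with infinite image, and let $(\nu_x)_{x\in X}$ be an equivariant family of probability measures on~$S^1$, with $P\nu=\nu$. Then the family is not constant, and no $\nu_x$ has an atom.
\end{lem}

\begin{proof}
If $\Gamma$ preserves a probability measure, then the rotation number is a homomorphism whose kernel fixes each point of the support (see \cite{Ghys}). Its image is finite, because $\Gamma$ does not map onto~$\Z$. So a finite-index subgroup has a fixed point, and must act trivially. This contradiction shows that there is no invariant probability measure, so the family is not constant.

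From $P\nu=\nu$ and the symmetry of~$\E$, we get $\E\sum_t\bigl(\nu_x\{t\}-\nu_y\{t\}\bigr)^2=0$. Hence the atomic part of $\nu_x$ is independent of~$x$. It is therefore invariant, so it is~$0$.
\end{proof}

Now let $X$ be the set of vertices of the complex in Theorem \ref{kazhdan}(\ref{zuk}), and let $m(x)$ be the number of triangles that contain~$x$. Let $P$ move from $x$ to a random other vertex of a random triangle at~$x$. We extend $\E$ to an average over the orbits of ordered triangles $(x,y,z)$, each weighted by the reciprocal of the order of its stabilizer. Given~$x$, the pair $(y,z)$ is then a uniformly random oriented edge of the link.

Let $\epsilon=\max_x\|(PF-F)_x\|_x$. Choose $\beta\in[0,1/2)$ that is at least the second eigenvalue of the random walk on each link. Apply this spectral bound to the Hilbert-space-valued function $y\mapsto F_y-F_x$, whose mean over the link of~$x$ is $(PF-F)_x$. With Lemma~\ref{triangle}, this gives
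\[ \tfrac12\,\E\,e(x,y)\le\E\langle F_y-F_x,F_z-F_x\rangle_x\le\beta\,\E\,e(x,y)+\epsilon^2 . \]
Thus there is a constant $C$, independent of~$F$, such that
\begin{equation}\label{gap}
\E\,e(x,y)\le C\epsilon^2 .
\end{equation}

For an action on the line, the field \eqref{resolvent} has $\epsilon\le\lambda$. So $\en\le C\lambda^2$, which contradicts Lemma~\ref{energy}. The same argument applies to finite-index subgroups of~$\Gamma$.

For an action on the circle with infinite image, the Markov--Kakutani theorem provides an equivariant family with $P\nu=\nu$. It has no atoms, by Lemma~\ref{circle}. Here $\epsilon=0$, so \eqref{gap} shows that $e(x,y)=0$ for all adjacent $x$ and~$y$. Then $F_x-F_y$ is equal to its mean on the supports of both $\nu_x$ and~$\nu_y$, so it is constant. Hence $\nu_x=\nu_y$, which contradicts Lemma~\ref{circle}.

\section{Other parts of Theorem \ref{kazhdan}}

\subsection*{(\ref{building}) Euclidean buildings}

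We may assume that $\Gamma$ preserves types. For a set $I$ of at least three types, let $Y_I$ be the subcomplex spanned by the vertices whose types are in~$I$. It is connected. The links of its simplices of codimension two are finite, connected, bipartite graphs. For distinct $j,k\in I$, let $\beta_I(j,k)$ be the largest second eigenvalue of the random walk on those links whose vertices have types $j$ and~$k$. In the face of type~$I$ of a Euclidean chamber, let $c_I(j,k)$ be the cosine of the dihedral angle between the facets opposite to $j$ and~$k$. We claim that there is some $\eta<1$, such that
\begin{equation}\label{angles}
\beta_I(j,k)\le\eta\,c_I(j,k)\qquad\text{for all $I,j,k$.}
\end{equation}

If $I$ consists of all types, then the link is a generalized $n$-gon with parameters $s,t\ge2$, and $c_I(j,k)=\cos(\pi/n)$. For $n=2,3,4,6$, the square of the second eigenvalue is, respectively,
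\[ 0,\qquad\frac{s}{(s+1)^2}<\frac14,\qquad\frac{s+t}{(s+1)(t+1)}<\frac12,\qquad\frac{s+t+\sqrt{st}}{(s+1)(t+1)}<\frac34 \]
\cite{FH}. So \eqref{angles} holds for this~$I$. (Compare \cite{Oppenheim}.)

To remove a type, we use a result of M.~Kassabov \cite[\S4]{Kassabov}. Suppose the Friedrichs angles between subspaces $V_1,V_2,V_3$ of a Euclidean space have cosines at most $\epsilon_{12},\epsilon_{13},\epsilon_{23}<1$. Then the cosine of the angle between $V_1\cap V_3$ and $V_2\cap V_3$ is at most
\[ \Psi(\epsilon_{12},\epsilon_{13},\epsilon_{23})=\frac{\epsilon_{12}+\epsilon_{13}\epsilon_{23}}{\sqrt{(1-\epsilon_{13}^2)(1-\epsilon_{23}^2)}} . \]
Assume $|I|\ge4$, and consider functions on the triangles in the link of a simplex of type $I\smallsetminus\{j,k,l\}$ in~$Y_I$. Let $V_1,V_2,V_3$ consist of the functions that do not depend on the vertex of type $j,k,l$, respectively. Since links are connected, $V_1\cap V_3$ and $V_2\cap V_3$ consist of the functions of the vertex of type~$k$ and of type~$j$. Residues of the same type have the same size, so uniform measures project to uniform measures. Hence
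\[ \beta_{I\smallsetminus\{l\}}(j,k)\le\Psi\bigl(\beta_I(j,k),\beta_I(j,l),\beta_I(k,l)\bigr). \]
By the spherical law of cosines, the numbers $c_I(j,k)\in[0,1)$ satisfy the same relation with equality. Since $\Psi$ is increasing and $\Psi(\eta c)\le\eta\Psi(c)$, the claim follows by induction.

Now fix $I$ with exactly three elements, and apply the construction of \S\ref{zuksec} to~$Y_I$. For $I=\{i,j,k\}$, let $\ell_i^2$ be the average of $e(y,z)$ over the edges of type $\{j,k\}$. If $x$ has type~$i$, let $M_j$ and $M_k$ be the means of $F_y-F_x$ over the two sides of its link. Then
$\langle M_j,M_k\rangle_x\le\|(M_j+M_k)/2\|_x^2\le\epsilon^2$.
By the spectral bound and Cauchy--Schwarz, the average of $\langle F_y-F_x,F_z-F_x\rangle_x$ over the triangles with $x$ of type~$i$ is therefore at most $\epsilon^2+\beta_I(j,k)\ell_j\ell_k$. So Lemma~\ref{triangle} and \eqref{angles} give
\[ \sum_i\ell_i^2\le6\epsilon^2+2\eta\sum_{j<k}c_I(j,k)\,\ell_j\ell_k\le6\epsilon^2+\eta\sum_i\ell_i^2 . \]
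(The last step holds because the Gram matrix of the three unit normals of a triangle is positive semidefinite.) This establishes \eqref{gap}, and the proof ends as in \S\ref{zuksec}.

\subsection*{(\ref{rankone}) Lattices of rank one}

We may assume that $\Gamma$ is torsion-free. Let $X$ be the symmetric space, with sectional curvatures in $[-4,-1]$, and let $N=\dim X$. We use orthonormal frames, and sum over repeated indices. The curvature tensor $R$ has the sign for which $R_{1212}$ is a sectional curvature. Let $I_{ijkl}=\delta_{ik}\delta_{jl}-\delta_{il}\delta_{jk}$.

Write $\mathrm{Ric}_{km}=-\rho\,\delta_{km}$ and $\frac12R_{ijkl}R_{ijml}=\kappa\,\delta_{km}$. Let $d=4$ for $\Sp(n,1)$, and $d=8$ for $F_4^{-20}$. The Jacobi operator of a unit vector has the nonzero eigenvalues $-4$ and~$-1$, with multiplicities $d-1$ and $N-d$. So $\rho=N+3d-4$. Averaging the trace of its square over the unit sphere gives $\rho^2+3\kappa=(N+2)(N+15d-16)$. Thus
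\[ (\rho,\kappa)=(4n+8,\ 40n+8)\quad\text{or}\quad(36,\ 288),\qquad\text{so}\qquad\kappa>4\rho . \]

For $Q=R+cI$, a symmetric tensor $T$, and a skew tensor~$B$, let
\[ Q(T)=Q_{ijkl}T_{ik}T_{jl}\qquad\text{and}\qquad q(B)=Q_{ijkl}B_{ij}B_{kl}. \]
Let $\Pi_v$ be the orthogonal projection to the quaternionic or octonionic line through~$v$. Orthonormal vectors $v,w$ span a plane of curvature $-1-3|\Pi_vw|^2$, and $|\Pi_vw|^2=\tr(\Pi_v\Pi_w)/d$. If $T$ has orthonormal eigenvectors $v_i$, with eigenvalues~$t_i$, it follows that
\begin{equation}\label{positivity}
(R+4I)(T)=3(\tr T)^2-\frac3d\tr\Bigl(\bigl(\textstyle\sum_it_i\Pi_{v_i}\bigr)^2\Bigr)\le3(\tr T)^2 .
\end{equation}

\begin{notation}
Let $\nu_x=dF_x$ be an equivariant family of atomless probability measures on $\R$ or~$S^1$, such that
\begin{equation}\label{harnack}
|\nabla^j\nu_x(Z)|\le C_j\,\nu_x(Z)\qquad\text{for all $j\ge1$ and all Borel sets $Z$.}
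\end{equation}
Here $\nabla$ differentiates in~$x$. The differential in a Stieltjes integral is still taken in~$t$. Let $\theta=\nabla F$ on the line, and $\theta=\nabla F-\int\nabla F\,d\nu$ on the circle. Then $\theta$ is equivariant, and the measure $d\theta_i$ is $\nabla_i\nu$. By \eqref{harnack}, $\theta$ and each of its covariant derivatives are uniformly bounded, and have uniformly bounded variation in~$t$. On the line, they vanish at $t=\pm\infty$.

Write $\nabla_i\theta_j=A_{ij}=T_{ij}+B_{ij}$, with $T$ symmetric and $B$ skew. On the line, $B=0$. On the circle, $B$ is a closed $2$-form that does not depend on~$t$, and differentiating $\int\theta_j\,d\nu=0$ shows that
\begin{equation}\label{gauge}
\int T\,d\nu=0\qquad\text{and}\qquad B_{ij}=\int\theta_i\,d\theta_j .
\end{equation}
We use $\lb\,\cdot\,\rb$ for integration in~$t$, followed by averaging over $\Gamma\backslash X$.
\end{notation}

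\begin{lem}\label{bochner}
If $Q=R+cI$ and $b=\int_{\Gamma\backslash X}q(B)$, then
\[ \lb Q(T)\,d\nu\rb-\tfrac12b=(\kappa-c\rho)\,\lb\,|\theta|^2\,d\nu\rb . \]
\end{lem}

\begin{proof}
Since $\Gamma\backslash X$ is complete and has finite volume, the divergence of a vector field has average~$0$ whenever the field and its divergence are bounded. We will apply this twice. Note that $Q$ is parallel, that $Q_{ijkl}T_{jl}$ is symmetric in $i$ and~$k$, and that the Bianchi identity gives
\[ Q_{ijkl}B_{ik}B_{jl}=-Q_{ijkl}B_{il}B_{jk}=\tfrac12q(B). \]
Let $Y=\lb Q_{ijkl}T_{jl}\theta_k\,d\theta_i\rb$.

The vector field $V_i=Q_{ijkl}\int\theta_kA_{jl}\,d\nu$ yields
\[ 0=\lb Q_{ijkl}A_{ik}A_{jl}\,d\nu\rb+\lb Q_{ijkl}\theta_k\nabla_i\nabla_j\theta_l\,d\nu\rb+\lb Q_{ijkl}\theta_kA_{jl}\,d\theta_i\rb . \]
The first term is $\lb Q(T)\,d\nu\rb+b/2$. By the Ricci identity, the integrand of the second is $-\frac12Q_{ijkl}R_{ijml}\theta_k\theta_m=-(\kappa-c\rho)|\theta|^2$. The third term is $Y-b/2$, because either $B=0$ or \eqref{gauge} holds. So it suffices to show that $Y=-b/2$.

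The vector field $V_j=Q_{ijkl}\int\theta_i\theta_k\,d\theta_l$ yields
\[ 0=\lb Q_{ijkl}A_{ji}\theta_k\,d\theta_l\rb+\lb Q_{ijkl}\theta_iA_{jk}\,d\theta_l\rb+\lb Q_{ijkl}\theta_i\theta_k\,dT_{jl}\rb . \]
Only $B$ contributes to the first term, which is~$-b$. In the second, $T$ contributes $-Y$ (interchange $k$ and~$l$), and $B$ contributes $-b/2$. Integrating by parts in~$t$ shows that the third is $-2Y$. Hence $3Y=-3b/2$.
\end{proof}

\noindent\emph{Actions on the line.}
Let $\psi(go,ho)$ be proportional to $\|\mathrm{Ad}(h^{-1}g)\|^{-s}$, using the Hilbert--Schmidt norm. Choose $s$ large, and normalize $\psi$ to be a Markov kernel. It satisfies $|\nabla^j\psi|\le C_j\psi$. It commutes with the heat semigroup, because both are radial. Let
\[ H=\psi*H^0\quad\text{and}\quad F=\lambda\int_0^\infty e^{-\lambda\tau}e^{\tau\Delta}H\,d\tau,\qquad\text{so that}\qquad\Delta F=\lambda(F-H). \]
Since $F$ is the convolution of $\psi$ with a field, \eqref{harnack} holds with constants that are independent of~$\lambda$. Let $\en=\lb\,|\nabla F|^2\,dF\rb$. Lemma~\ref{bochner}, with $c=4$, and \eqref{positivity} give
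\begin{equation}\label{small}
(\kappa-4\rho)\,\en\le3\lambda^2 .
\end{equation}

On the other hand, define $h$ as in the proof of Lemma~\ref{energy}. For a polynomial~$p$, take the divergence of $\int p(F)\nabla F\,dF$, and use the equality
$\int p(F)\theta_i\,d\theta_i=-\frac12\int p'(F)|\theta|^2\,dF$.
The result is
\[ \lambda\int_0^1p(r)\bigl(r-h(r)\bigr)\,dr=\lb p(F)\,\Delta F\,dF\rb=-\tfrac12\lb p'(F)\,|\nabla F|^2\,dF\rb . \]
So $\int_0^1h=1/2$ and $\en=2\lambda\int_0^1r\bigl(h(r)-r\bigr)\,dr$.

By \eqref{harnack}, $\nabla F_x(t)$ is a uniformly Lipschitz function of $r=F_x(t)$ that vanishes at $r=0$ and $r=1$. Therefore $\|\nabla F_x\|_\infty^3\le C\int|\nabla F_x|^2\,dF_x$. Since $\en\to0$ and $\nabla^2F$ is uniformly bounded, $\|\nabla F_x\|_\infty\to0$ uniformly on compact subsets of~$X$. So $\|F_x-F_y\|_\infty\to0$ for all $x,y$, and the last paragraph of the proof of Lemma~\ref{energy} shows that $h\to\mathbf 1_{(1/2,1)}$. Hence $\en/\lambda\to1/12$. This contradicts \eqref{small}.

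\medbreak\noindent\emph{Actions on the circle.}
Suppose $\Gamma$ acts on $S^1$ with infinite image. Apply the Markov--Kakutani theorem to the heat semigroup, acting on the weak$^*$ compact convex set of measurable equivariant families of probability measures. We obtain a family for which each function $x\mapsto\nu_x(Z)$ is harmonic. The interior estimates for nonnegative harmonic functions give \eqref{harnack}, and Lemma~\ref{circle} (with $P=e^\Delta$) shows that there are no atoms. Harmonicity implies that $\tr T$ is independent of~$t$, so $\tr T=0$, by \eqref{gauge}.

Take $c=\kappa/\rho>4$. Since $I(T)=-|T|^2$, Lemma~\ref{bochner} and \eqref{positivity} give
\[ \tfrac12b\le-(c-4)\,\lb\,|T|^2\,d\nu\rb . \]
It suffices to show that $b\ge0$. Indeed, $T$ then vanishes on the support of~$\nu$, and it is constant across each gap of the support, so $T=0$. Hence each $\nu_x(Z)$ has zero Hessian and is bounded, so it is independent of~$x$. This contradicts Lemma~\ref{circle}.

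View $R$ and $Q$ as operators on $2$-forms, normalized so that $I$ is the identity. For $F_4^{-20}$, the operator $R$ is $-8$ on $\mathfrak{spin}(9)$ and $0$ on its orthogonal complement. Since $c=8$, we have $q(B)\ge0$ at every point.

For $\Sp(n,1)$, write a $2$-form as $\xi=\xi_1+\xi_2+\xi_3$, with $\xi_1\in\mathfrak{sp}(1)$, $\xi_2\in\mathfrak{sp}(n)$, and $\xi_3$ orthogonal to both. The eigenvalues of $R$ on these summands are $-4n$, $-4$, and~$0$. With $\sigma=2(n-1)/(n+2)$, we therefore have
\[ \tfrac12q(\xi)=-(2n+1)\sigma|\xi_1|^2+3\sigma|\xi_2|^2+c|\xi_3|^2 . \]
Since $B$ is closed and square-integrable, it is the sum of an $L^2$ harmonic form and an $L^2$ limit of differentials of compactly supported $1$-forms. Parallel endomorphisms commute with the Hodge Laplacian, and $L^2$ harmonic forms are closed and coclosed. So the two summands are orthogonal for $\int q$, and we may treat them separately. Let $J_1,J_2,J_3$ be a local quaternionic structure, with K\"ahler forms $\omega_1,\omega_2,\omega_3$.

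Suppose $\xi$ is the differential of a compactly supported $1$-form. The $4$-form $\Omega=\sum_\alpha\omega_\alpha\wedge\omega_\alpha$ is parallel, so $\int\langle\xi\wedge\xi,\Omega\rangle=0$. The integrand is a nonzero constant multiple of
\[ \sum_\alpha\bigl(\langle J_\alpha,\xi\rangle^2-2\langle J_\alpha\xi J_\alpha^{-1},\xi\rangle\bigr)=2\bigl((2n+1)|\xi_1|^2-3|\xi_2|^2+|\xi_3|^2\bigr). \]
Hence $\int q(\xi)=2(c+\sigma)\int|\xi_3|^2\ge0$.

Suppose $\xi$ is $L^2$ harmonic. Then so is $\xi_1$, so $\xi_1$ is closed. Writing $\nabla\xi_1=\sum_\alpha a_\alpha\otimes\omega_\alpha$, we have $\sum_\alpha a_\alpha\wedge\omega_\alpha=0$. Evaluate this on $(v,w,J_\alpha w)$, where $w\ne0$ is orthogonal to the quaternionic line through~$v$. (This is possible because $n\ge2$.) We find that $a_\alpha(v)=0$. So $\xi_1$ is parallel, and it must be~$0$, because the holonomy group contains $\Sp(1)$. Hence $q(\xi)\ge0$.

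Therefore $b\ge0$, as required.

\section{Proof of Theorem \ref{product}}

\begin{notation}
Let $X=G=G_1\times G_2$, with Haar measure, and let $\Gamma$ act on the left. Let $\mu_i$ be a symmetric probability measure on~$G_i$ whose density is continuous, compactly supported, and positive on a compact generating neighborhood of~$e$. Let
\[ P_iw(x)=\int_{G_i}w(xg)\,d\mu_i(g)\qquad\text{and}\qquad P=P_1P_2 . \]
Then $P$ is as in Notation~\ref{setup}. The proof of \eqref{flux} uses only symmetry, so \eqref{flux} also holds for $P_1$ and for the powers of~$P$.

A field $u$ with $J=\R$ is \emph{tame} if it is continuous, and the norm of $x\mapsto\|u_{xg}-u_x\|_\infty$ in $L^2(\Gamma\backslash G)$ is a locally bounded function of~$g$.
\end{notation}

The following Liouville property holds for any action of $\Gamma$ on~$\R$.

\begin{lem}\label{liouville}
Let $(P',\mu')$ be $(P,\mu_1\times\mu_2)$ or $(P_1,\mu_1)$, and let $u$ be a tame field with $P'u=u$. Let $w$ be a $\Gamma$-invariant Borel function on $G\times\R$, such that $P'w=w$, and $|w(x,t)|\le V(x)$ for some $V\in L^2(\Gamma\backslash G)$. Then $w(xg,t)=w(x,t)$ for $\mu'$-a.e.~$g$, a.e.~$x$, and $du_x$-a.e.~$t$.
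\end{lem}

\begin{proof}
For a $\Gamma$-invariant function $z\ge0$, let $\Lambda(z)=\int_{\Gamma\backslash G}\int z(x,t)\,du_x(t)$. By symmetry and $P'u=u$, we have $\Lambda(P'z)=\Lambda(z)$.

For $s\ne0$, the expression $|s'|-|s|-\operatorname{sgn}(s)(s'-s)$ equals $2|s'|$ if $ss'<0$, and equals $0$ otherwise. Put $s=u_x(t)$ and $s'=u_{xg}(t)$. The linear term disappears on averaging over~$g$, so
\[ \Lambda\bigl(P'|u|-|u|\bigr)=2\Phi_u(0)<\infty, \]
where $\Phi_u$ is formed with~$P'$.

Let $\hat w=\sqrt{1+w^2}$ and $z=(\hat w-\epsilon|u|)^+$, for $\epsilon>0$. Then $\Lambda(z)\le\epsilon^{-1}\int_{\Gamma\backslash G}(1+V^2)<\infty$, so $\Lambda(P'z-z)=0$. Where $z=0$, we have $P'z-z\ge0$. Where $z>0$, we have
\[ P'z-z\ge(P'\hat w-\hat w)-\epsilon\bigl(P'|u|-|u|\bigr), \]
and both expressions in parentheses are nonnegative, by convexity. Therefore
\[ \Lambda\bigl(\mathbf 1_{\{z>0\}}(P'\hat w-\hat w)\bigr)\le2\epsilon\,\Phi_u(0). \]
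Letting $\epsilon\to0$ gives $P'\hat w=\hat w$ a.e. The conclusion follows from strict convexity.
\end{proof}

\begin{prop}\label{coordinates}
After conjugating $\varphi$ by a homeomorphism of~$\R$, there is a tame field $u$ with $Pu=u$.
\end{prop}

\begin{proof}
Take $o=e$ and $F$ as in \eqref{resolvent}. Let $u=(F-a_\lambda)/\sqrt\lambda$, so $|Pu-u|\le\sqrt\lambda$. We establish three estimates, with constants independent of~$\lambda$, and then pass to a limit. Let $D$ be any compact neighborhood of $e$ in~$G$.

\emph{Step 1. For some $L$, the maps $f_{xy}=u_y\circ u_x^{-1}$ with $x,y\in D$ are $L$-Lipschitz.}
We have $F=P\tilde F$, where $\tilde F$ is defined by \eqref{resolvent} with $H^0$ in place of~$H$. The measures $d\tilde F_x$ satisfy $P\,d\tilde F\le2\,d\tilde F$. Let $k_n$ be the kernel of~$P^n$, and choose $n$ and~$C$ so that $k(y,\cdot)\le Ck_{n+1}(x,\cdot)$ for all $x,y\in D$. Then
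$dF_y\le C(P^{n+1}d\tilde F)_x\le2^nC\,dF_x$.

\emph{Step 2. The norms $\|u_x-u_y\|_\infty$ are bounded for $x,y\in D$.}
Choose $n$ so that $k_n>0$ on $D\times D$. Since $|P^nF-F|\le n\lambda$, applying \eqref{flux} to $F$ and $P^n$ shows that $\Phi_u\le n$, where $\Phi_u$ is formed with~$P^n$. An $L$-Lipschitz map $f$ satisfies $\Phi_f(r)\ge(f(r)-r)^2/(2L)$. Also, $D$ meets each $\Gamma$-orbit in a bounded number of points. Therefore
\[ \int_D\int_D|f_{xy}(r)-r|\,dx\,dy\le C\qquad\text{for all $r$.} \]
Fix $t$, and let $r$ be a median of $x\mapsto u_x(t)$ on~$D$. If $u_x(t)\le r$, then $u_y(t)\le f_{xy}(r)$. Averaging over these~$x$ bounds $\int_D(u_y(t)-r)^+\,dy$, and the negative part is bounded in the same way. Apply this to a larger compact set, which contains the support of $k(x,\cdot)$ for all $x\in D$. Since $|Pu-u|\le1$, we obtain a bound on $|u_x(t)-r|$ for $x\in D$, as desired.

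Two consequences will be used. First, $\|u_\gamma-u_e\|_\infty\le M|\gamma|$ for $\gamma\in\Gamma$, with $M$ constant. Second,
\begin{equation}\label{equi}
\|u_x-u_y\|_\infty\le2\sqrt\lambda+C\,\|k(x,\cdot)-k(y,\cdot)\|_1\qquad\text{for $x,y\in D$.}
\end{equation}

\emph{Step 3. The invariant function $W(x)=\|u_x-u_{\pi(x)}\|_\infty$ is at most a fixed $W_0\in L^2(\Gamma\backslash G)$.}
If $\Gamma$ is cocompact, take $\fd$ to be relatively compact, and use Step~2. In general, for $x\in\fd$, we have
\[ W(x)\le PW(x)+1+M\int k(x,y)\,|\pi(y)|\,dy , \]
and the last term is in~$L^2$. By Step~2, $W$ is uniformly bounded on some subset $Z$ of $\Gamma\backslash G$ of positive measure. Let $P_0$ be the compression of $P$ to the functions that vanish on~$Z$. Weak cocompactness gives $P$ a spectral gap below~$1$ on $L^2_0(\Gamma\backslash G)$. Since $P_0$ is self-adjoint and preserves positivity, it follows that $\|P_0\|<1$. The restriction $W'$ of $W$ to the complement of~$Z$ satisfies $W'\le P_0W'+V$, for a fixed $V\in L^2$. For each~$\lambda$, the function $W'$ is bounded, so iteration yields $W'\le\sum_nP_0^nV$. This proves the assertion. In particular,
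\begin{equation}\label{dominate}
\|u_{xg}-u_x\|_\infty\le W_0(x)+M|\pi(xg)|+W_0(xg)\qquad\text{for a.e.\ $x\in\fd$.}
\end{equation}

\emph{Step 4. Passage to the limit.}
Since $a_\lambda\to1/2$, the ranges of the fields $u$ exhaust~$\R$. By Steps 1 and~2 and \eqref{equi}, along a sequence $\lambda\to0$ the maps $u_x\circ u_e^{-1}$ converge to homeomorphisms $U_x$ of~$\R$, locally uniformly on $G\times\R$. The conjugates $u_e\varphi(\gamma)u_e^{-1}$ converge to $\varphi'(\gamma)=U_{\gamma^{-1}}$. So $\varphi'$ is an action, $U$ is a field for~$\varphi'$, and $PU=U$. By \eqref{dominate}, $U$ is tame. By Lemma~\ref{energy} and dominated convergence, $\Phi_U\equiv1/4$.

If $\varphi'$ had a fixed point~$r$, then $x\mapsto U_x(r)$ would be a $P$-invariant function in $L^2(\Gamma\backslash G)$. It would be constant, so $\Phi_U(r)=0$. Thus $\varphi'$ has no fixed point.

It remains to show that $\varphi'$ is conjugate to~$\varphi$. Since $|u_e(\gamma0)|\le M|\gamma|$, we may assume that $u_e$ converges pointwise to a nondecreasing map $\zeta\colon\R\to\R$. We have $\zeta\circ\varphi(\gamma)=\varphi'(\gamma)\circ\zeta$. Because $\varphi'$ has no fixed point, $\zeta$ is unbounded in both directions. The set where $\zeta$ is locally constant is a proper, open, $\varphi$-invariant set, so it is empty.

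Suppose $\zeta$ jumps across an interval $(a,b)$ at~$t_0$. Some $\gamma$ of word length~$1$ moves $t_0$ to the right. Then $\varphi'(\gamma)a\ge b$, so $b-a\le M$. Define $w(x,r)=U_x(b)-U_x(a)$ whenever $r$ is in such an interval $(a,b)$, and $w(x,r)=0$ otherwise. Lemma~\ref{liouville} applies to $\varphi'$, $U$, and~$w$, with $V=M+2W_0$. It shows that $U_x(b)-U_x(a)$ is independent of~$x$. So $\zeta$ has jumps of the same size at all points of the dense orbit of~$t_0$, which is impossible. Therefore $\zeta$ is a homeomorphism.
\end{proof}

Let $u$ be as in the proposition. Applying Lemma~\ref{liouville} to $P$ and $w=P_1u-u$ shows that $w$ is independent of~$x$. It is then a continuous invariant function of~$t$, so it is constant. By \eqref{flux} for~$P_1$, twice this constant is the derivative of a bounded function on~$\R$. Hence $P_1u=u$.

We may now apply the lemma to $P_1$ and $w(x,t)=u_{xg}(t)-u_x(t)$, for $g\in G_2$. It shows that this function is invariant under right translation by~$G_1$. That is,
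\begin{equation}\label{split}
u_{(x_1,x_2)}=u_{(x_1,e)}+u_{(e,x_2)}-u_{(e,e)} .
\end{equation}

Let $\nu^1_{x_1}$ be the greatest lower bound of the Radon measures $du_{(x_1,x_2)}$, for $x_2\in G_2$. By \eqref{split}, the measure $\nu^2_{x_2}=du_{(x_1,x_2)}-\nu^1_{x_1}$ does not depend on~$x_1$. Both families are nonnegative, atomless, and equivariant. Regarding $G_i$ as a subgroup of~$G$, we have
\[ \nu^i_x-\nu^i_e=du_x-du_e\qquad\text{for $x\in G_i$.} \]
At least one of $\nu^1_e$ and $\nu^2_e$ is nonzero. We use only the properties just listed, so we may assume that $\nu^1_e\ne0$. The $\nu^1_x$-measure of a bounded interval is a continuous, nonnegative, $P_1$-invariant function of~$x$. It therefore vanishes everywhere or nowhere. So the support of $\nu^1_x$ is independent of~$x$. Being $\Gamma$-invariant, it is all of~$\R$.

Let $v_e$ be a primitive of~$\nu^1_e$, so $v_e$ is a homeomorphism onto an open interval. For $x\in G_1$, let $v_x=v_e+u_x-u_e$, which is a primitive of~$\nu^1_x$. For $\gamma=(\gamma_1,\gamma_2)\in\Gamma$, the difference
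\[ \chi(\gamma)=v_{\gamma_1x}(\gamma t)-v_x(t) \]
is independent of~$t$, by equivariance. It is independent of~$x$, by \eqref{split}. So $\chi\colon\Gamma\to\R$ is a homomorphism, and
\[ v_e(\gamma t)=v_{\gamma_1^{-1}}(t)+\chi(\gamma). \]
Thus $\varphi(\gamma)\to\mathrm{id}$ whenever $\bigl(\gamma_1,\chi(\gamma)\bigr)\to(e,0)$. Since $\Homeo^+(\R)$ is a Polish group, $\varphi$ extends to a continuous action $\bar\varphi$ of the closure $\bar\Gamma$ of $\{(\gamma_1,\chi(\gamma))\}$ in $G_1\times\R$. If $\operatorname{Hom}(\Gamma,\R)=0$, then $\bar\Gamma=G_1$, and the proof is complete.

Assume instead that the centralizer of $\varphi(\Gamma)$ is trivial. Let $\gamma^{(n)}$ be a sequence in~$\Gamma$ whose projections to $G_1$ tend to~$e$. It suffices to show that $\varphi(\gamma^{(n)})\to\mathrm{id}$. For each $\delta\in\Gamma$, the commutators $[\gamma^{(n)},\delta]$ tend to the identity in~$\bar\Gamma$. The group $\bar\Gamma/\ker\bar\varphi$ has no nontrivial compact subgroup, so it is a Lie group, by the Gleason--Yamabe theorem.

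If it is discrete, then $\varphi(\gamma^{(n)})$ eventually commutes with a finite generating set of $\varphi(\Gamma)$, so it is eventually trivial.

If not, its identity component has no fixed point (because the fixed-point set is $\Gamma$-invariant), so it is transitive. By Lie's classification (see \cite{Ghys}), it is conjugate to the group of translations, the affine group, or the universal cover of $\SL(2,\R)$. In the last case, the center would commute with $\varphi(\Gamma)$, which is excluded. So $\varphi(\Gamma)$ normalizes the group of translations, and therefore consists of affine maps. It is nonabelian, so it contains a nontrivial translation and an element of slope~$\ne1$. Commutators with the first show that the slope of $\varphi(\gamma^{(n)})$ tends to~$1$. Commutators with the second then show that $\varphi(\gamma^{(n)})\to\mathrm{id}$.

\section{Proofs of Theorem \ref{arith} and the corollaries}

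We use a standard fact (see \cite{DNR}): a finitely generated group that acts nontrivially on~$\R$ either maps onto~$\Z$, or has an action on~$\R$ whose orbits are all dense.

\begin{proof}[Proof of Theorem \ref{arith}]
The background on arithmetic groups is in \cite{Margulis}. Let $S_0$ be the set of places in $S$ at which $\mathbf G$ is isotropic. Then $\Gamma$ is a lattice in $\prod_{v\in S_0}\mathbf G(K_v)$. By the Normal Subgroup Theorem \cite[Ch.~VIII]{Margulis}, each noncentral normal subgroup of $\Gamma$ has finite index. In particular, $\operatorname{Hom}(\Gamma,\R)=0$.

Suppose $\mathbf G$ is $K$-isotropic. If $K$ is a number field, the conclusion is proved in \cite{LM} when $S$ has a finite place, and in \cite{DH} otherwise. In positive characteristic, $\Gamma$ contains noncentral unipotent elements, which have finite order. So the kernel of any action on~$\R$ has finite index, and the action is trivial.

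Now suppose $\mathbf G$ is $K$-anisotropic, so $\Gamma$ is cocompact and finitely generated. If $S_0$ is a single archimedean place, apply \cite{DH}. If it is a single nonarchimedean place, apply Theorem \ref{kazhdan}(\ref{building}) to the Bruhat--Tits building.

Otherwise, divide $S_0$ into two nonempty parts, with corresponding products $G_1$ and~$G_2$. For $v\in S_0$, every proper normal subgroup of $\mathbf G(K_v)$ is central, because $\mathbf G$ is simply connected and $K_v$-isotropic. Together with strong approximation, this shows that $\Gamma$ is irreducible in $G_1\times G_2$. If $\Gamma$ acted nontrivially on~$\R$, then Theorem~\ref{product} would give a nontrivial continuous action of some $\mathbf G(K_v)$. This is impossible, since the kernel would contain every compact subgroup, and so could not be central.

Conjecture~\ref{conj} reduces to the case just proved, by restriction of scalars and passage to the simply connected cover.
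\end{proof}

\begin{proof}[Proof of Corollary \ref{lie}]
By theorems of Kazhdan and Kostant, the groups with property~(T) are those of real rank $\ge2$, and those locally isomorphic to $\Sp(n,1)$ with $n\ge2$, or to $F_4^{-20}$. For these, apply \cite{DH} and Theorem \ref{kazhdan}(\ref{rankone}). The others are locally isomorphic to $\mathrm{SO}(n,1)$ or $\mathrm{SU}(n,1)$, and have lattices that map onto~$\Z$ \cite{Millson,Kazhdan}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{tdlc}]
Suppose $\Gamma$ is a nontrivial, left-orderable, irreducible lattice. It is torsion-free, so all orbits of a compact open subgroup on $\Gamma\backslash G$ have the same positive measure. Hence $\Gamma$ is cocompact and finitely generated.

Any continuous homomorphism from $G_i$ to $\R$ or to $\Homeo^+(\R)$ has open kernel. It therefore has finite image, so it is trivial. Shalom \cite{Shalom} proved that every homomorphism from a cocompact irreducible lattice to~$\R$ extends continuously to~$G$. So $\operatorname{Hom}(\Gamma,\R)=0$. Theorem~\ref{product} now provides a nontrivial continuous action of some $G_i$ on~$\R$, which is a contradiction.
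\end{proof}

\end{document}
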